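\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\T}{\mathrm{T}}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\allowdisplaybreaks

\begin{document}

\title{\textbf{Almost All Graphs Are Determined by Their Generalized $Q$-Spectrum}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $Q=D+A$ be the signless Laplacian matrix of a graph $G$ on $n$ vertices. The generalized $Q$-spectrum of $G$ consists of the $Q$-spectra of $G$ and of its complement. Arithmetic conditions on a walk-matrix can certify that a given graph is determined by these data, but they are not known to hold for a positive proportion of graphs. For the adjacency matrix, Xiang recently showed that the generalized spectrum determines almost all graphs. His proof relies on Seidel switching, a symmetry that $Q$ does not have. We prove that almost all graphs are determined by their generalized $Q$-spectrum. In fact, outside a set of superpolynomially small density, $G$ is determined by the $2n$ integers $e^{\T}Q^ke$, $0\le k<2n$, where $e$ is the all-one vector. The main tool is a geometric sieve for matrices with bounded off-diagonal entries, which treats all large maximal ideals of $\Z[x]$ at once.

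\medskip
\noindent\textbf{Key Words:} Graph spectra; Signless Laplacian; Determined by generalized spectrum; Random graphs; Geometric sieve.\\
\noindent\textbf{AMS Classification:} 05C50, 05C80, 60B20
\end{abstract}

\section{Introduction}

How much of a graph can be recovered from eigenvalues? Van Dam and Haemers~\cite{DH} suggested, and Haemers~\cite{Ha} conjectured, that the adjacency spectrum determines almost all graphs up to isomorphism. The conjecture is open; see Koval and Kwan~\cite{KK} for background. The same question is asked of other graph matrices. Among these, the \emph{signless Laplacian} $Q(G)=D(G)+A(G)$, where $D(G)$ is the diagonal matrix of degrees, has received particular attention. In the enumeration of Haemers and Spence~\cite{HS}, it leaves far fewer graphs on $11$ vertices undetermined than the adjacency matrix or the Laplacian does.

General methods are available when the spectrum of the complement $\bar G$ is also given. A graph is \emph{determined by its generalized spectrum} (DGS) if the spectra of $A(G)$ and $A(\bar G)$ determine it. It is \emph{determined by its generalized $Q$-spectrum} (DGQS) if the spectra of $Q(G)$ and $Q(\bar G)$ do. Wang and Xu~\cite{WX} reduced the first property to a question about denominators of rational orthogonal matrices. This led to Wang's square-free criterion~\cite{Wa}, which Qiu, Wang, Wang and Zhang~\cite{QWWZ} strengthened by means of the Smith Normal Form of the walk-matrix. For the signless Laplacian, put $Q=Q(G)$ and
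\[
W=W(G):=[e,Qe,\ldots,Q^{n-1}e],
\]
where $e$ is the all-one vector. The corresponding criterion reads as follows.

\begin{theorem}[Qiu, Ji and Wang~\cite{QJW}]\label{QJW}
If $2^{-\lfloor(3n-2)/2\rfloor}\det W$ is odd and square-free, then $G$ is DGQS.
\end{theorem}

Constructions based on Theorem~\ref{QJW} are given in~\cite{GG,TWCS}. A central purpose of such criteria is to show that many graphs are determined by their spectra. However, the frequency of square-free walk determinants is known only conjecturally~\cite{LVW}. For the adjacency matrix, Xiang recently avoided this difficulty.

\begin{theorem}[Xiang~\cite{Xi}]\label{Xiang}
Almost all graphs are DGS.
\end{theorem}

To control large primes, Xiang conjugates the Seidel matrix by a random diagonal sign matrix. This turns $e$ into a random vector that is independent of the matrix. The device is unavailable for $Q$, because Seidel switching changes the degrees. As far as we know, DGQS graphs had not been shown to have even positive density. We prove that they have density one.

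\begin{theorem}\label{DGQS}
Almost all graphs are DGQS. More precisely, for every fixed $C$ and all large $n$, the random graph $G(n,1/2)$ is DGQS with probability at least $1-\exp(-(\log n)^C)$.
\end{theorem}

A stronger statement is Theorem~\ref{Main} in Section 2.2. Its proof does not use Theorem~\ref{Xiang}. The key new ingredient is a substitute for the geometric sieve of Ekedahl~\cite{Ek} and Poonen~\cite{Po}. That sieve shows that coprime polynomials rarely have values with a large common prime factor, but it needs variables that range over long intervals. Our variables take two values each. We consider instead a whole cube of degree-preserving modifications of $G$, and capture all their bad primes with one auxiliary polynomial of low degree.

Section 2 contains the algebraic preliminaries and the main results. Section 3 proves Theorem~\ref{Main}. Section 4 gives an example, and Section 5 says what remains open.

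\section{Preliminaries and main results}

\subsection{Preliminaries}

Graphs have vertex set $\{1,\ldots,n\}$, and $\xi_{ij}\in\{0,1\}$ is the indicator of the edge $ij$. If $a$ is a vector with entries in any abelian group, then
\begin{equation}\label{row}
(Qa)_i=\sum_{j\ne i}\xi_{ij}(a_i+a_j).
\end{equation}
We write $e_1,\ldots,e_n$ for the standard basis. Characters take values in $\R/\Z$. For $\theta\in\R/\Z$, let $\|\theta\|$ be the distance to $0$, and let $\psi(\theta)=\exp(2\pi\sqrt{-1}\,\theta)$. The \emph{$2$-rank} of a finite abelian group $\Gamma$ is $\dim_{\F_2}\Gamma/2\Gamma$.

The first lemma is the standard reduction of~\cite{JN,WX,QJW}.

\begin{lemma}\label{ortho}
Suppose that $\det W(G)\neq0$ and that a graph $G'$ satisfies
\begin{equation}\label{moments}
e^{\T}Q(G')^ke=e^{\T}Q(G)^ke\qquad(0\le k<2n).
\end{equation}
Then $U^{\T}Q(G)U=Q(G')$ and $Ue=e$ for some rational orthogonal matrix $U$. Condition~\eqref{moments} holds whenever $G$ and $G'$ have the same generalized $Q$-spectrum.
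\end{lemma}

\begin{proof}
With $W'=W(G')$, condition~\eqref{moments} gives $W'^{\T}W'=W^{\T}W$ and $W'^{\T}Q(G')W'=W^{\T}QW$. So $U=WW'^{-1}$ has the required properties. Since $Q(\bar G)=(n-2)I+ee^{\T}-Q$, the generalized $Q$-spectrum determines
\[
\frac{\det(xI-Q+ee^{\T})}{\det(xI-Q)}=1+\sum_{k\ge0}\frac{e^{\T}Q^ke}{x^{k+1}}.\qedhere
\]
\end{proof}

We record the denominators of $U$ in a finite $\Z[x]$-module. This is the isotropic subspace argument of~\cite{WX,Wa}, in the language of modules used in~\cite{LVW,Xi}.

\begin{definition}
An \emph{obstruction} for $G$ is a triple $(\Gamma,\Lambda,a)$, where $\Gamma$ is a finite abelian group generated by $a_1,\ldots,a_n$ and $\Lambda\in\End\Gamma$, such that
\[
(Qa)_i=\Lambda a_i\ \text{ for all }i,\qquad \sum_i a_i=0,\qquad \sum_i a_i\otimes a_i=0\ \text{ in }\Gamma\otimes_{\Z}\Gamma .
\]
\end{definition}

Here $\Gamma$ is a $\Z[x]$-module with $x$ acting as $\Lambda$, and every quotient module is again an obstruction.

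\begin{lemma}\label{obs}
Let $U$ be a rational orthogonal matrix such that $U^{\T}QU$ and $U^{\T}e$ are integral. Let $\Gamma=\Z^n/(\Z^n\cap U\Z^n)$, let $a_i$ be the class of $e_i$, and let $\Lambda$ be induced by $Q$. Then:

\noindent{\rm(i)} $(\Gamma,\Lambda,a)$ is an obstruction;

\noindent{\rm(ii)} the characters of $\Gamma$ are the maps $a_i\mapsto q_i \bmod 1$ with $q\in U\Z^n$;

\noindent{\rm(iii)} $\F_2^n$ has a $Q$-invariant subspace whose dimension is the $2$-rank of $\Gamma$ and whose vectors all have weight divisible by $4$.
\end{lemma}

\begin{proof}
Both $\Z^n$ and $U\Z^n$ are $Q$-invariant and contain $e$. This gives the first two conditions in the definition. By the Smith Normal Form, $\Z^n$ has a basis $(z_i)$ such that $(r_iz_i)$ is a basis of $U\Z^n$ for some positive rationals $r_i$. Then $\Gamma=\bigoplus\Z/m_i$, where $m_i$ is the numerator of $r_i$. The tensor $\sum e_i\otimes e_i$ equals $\sum Ue_i\otimes Ue_i$. So its coefficient of $z_i\otimes z_j$ lies in $\Z\cap r_ir_j\Z$ and is divisible by $\gcd(m_i,m_j)$. This proves (i).

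The dual lattice of $\Z^n\cap U\Z^n$ is $\Z^n+U\Z^n$, which gives (ii). For (iii), take the vectors $2q\bmod 2$ that come from characters of order at most $2$. They form an invariant subspace of the stated dimension, and $(2q)^{\T}(2q)\equiv0\pmod4$.
\end{proof}

For nonzero $f\in\Z[x]$, put $h(f)=\deg f+\log_2\|f\|_1$, where $\|f\|_1$ is the sum of the absolute values of the coefficients. Irreducible elements of $\Z[x]$ are taken up to sign and include the prime numbers.

\begin{lemma}\label{Zx}
Let $f\in\Z[x]$ be nonzero.

\noindent{\rm(i)} The distinct irreducible factors $\varphi$ of $f$ satisfy $h(\varphi)\ge1$ and $\sum h(\varphi)\le2h(f)$.

\noindent{\rm(ii)} If $\varphi$ is irreducible and $\varphi\nmid f$, then at most $2h(\varphi)h(f)$ prime ideals contain both $\varphi$ and $f$.
\end{lemma}

\begin{proof}
The Mahler measure $M$ is multiplicative, and $1\le M(f)\le\|f\|_1\le2^{\deg f}M(f)$. This gives (i). For (ii), it suffices to show that distinct irreducibles $\varphi,\varphi'$ lie in at most $h(\varphi)h(\varphi')$ common prime ideals. This is clear if one of them is constant. Otherwise their resultant $r$ is nonzero, and each common prime ideal contains a prime $p\mid r$. The number containing a given $p$ is at most the degree of $\gcd(\varphi,\varphi')$ over $\F_p$. This degree is at most the corank of the Sylvester matrix modulo $p$, hence at most the exponent of $p$ in $r$. Finally, $\log_2|r|\le h(\varphi)h(\varphi')$ by Hadamard's inequality.
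\end{proof}

Let $\mathcal P(f)$ consist of the zero ideal, the ideals generated by irreducible factors of $f$, and the prime ideals containing two distinct such factors. Then $|\mathcal P(f)|=O(1+h(f)^2)$. Every prime ideal contains exactly the same factors of $f$ as some member of $\mathcal P(f)$.

The next lemma supplies the auxiliary polynomials. Its point is that the degree is much smaller than $N$.

\begin{lemma}\label{aux}
Consider $N$ ideals of $\Z[w_1,\ldots,w_m]$. Suppose that each is generated by $r$ linear forms in disjoint sets of variables, where every form has coefficients in $\{0,1,2\}$ and some coefficient equal to $1$. Then the ideals have a common element $P\ne0$ with coprime coefficients, $\deg P\le d:=\lceil m(2N)^{1/r}\rceil$ and $\log\|P\|_1=O(md)$.
\end{lemma}

\begin{proof}
A polynomial of degree at most $d$ has $M=\binom{d+m}{m}$ coefficients. To test membership in one ideal, eliminate $r$ variables. This gives $\binom{d+m-r}{m-r}\le(m/d)^rM\le M/(2N)$ linear equations, with integer coefficients of size at most $(2m)^d$. There are at most $M/2$ equations in all, so Siegel's lemma gives a nonzero integer solution with entries at most $M(2m)^d$. Divide it by its content.
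\end{proof}

To show that an auxiliary polynomial does not vanish, we pass from hypersurfaces to hyperplanes. Related arguments with translates of a variety occur in Kwan and Sauermann~\cite{KS}.

\begin{lemma}\label{box}
Let $F$ be algebraically closed of characteristic $p>d\ge1$, and let $P\neq0$ be a polynomial on $F^m$ of degree at most $d$. Let $X_1,\ldots,X_m$ be independent, finitely supported random vectors with $\Pr(P(X_1+\cdots+X_m)=0)\ge\delta>0$. Then some $X_i$ lies in some affine hyperplane with probability at least $(\delta/(4^md))^{m+1}$.
\end{lemma}

\begin{proof}
Suppose that $Z$ is defined by equations of degree at most $d$ and that $\Pr(X+X'\in Z)\ge\eta$, with $X,X'$ independent. Let $\nu$ be the law of $X$ restricted to $\{z:\Pr(z+X'\in Z)\ge\eta/2\}$. Its total mass is at least $\eta/2$. Choose an irreducible variety $C\subseteq F^m$ that maximizes
\[
\nu(C)\,(4d/\eta)^{\operatorname{codim}C}/\deg C .
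\]
Comparison with $F^m$ gives $\nu(C)\ge(\eta/4d)^{m+1}$. If $C+z'\not\subseteq Z$, then by B\'ezout's theorem $C\cap(Z-z')$ is covered by varieties of dimension $\dim C-1$ and total degree at most $d\deg C$. By maximality, its mass is at most $\eta\nu(C)/4$. The mean of $\nu(C\cap(Z-X'))$ is at least $\eta\nu(C)/2$. Hence $X'$ lies in $Z'=\{z':C+z'\subseteq Z\}$ with probability at least $\eta/4$. The set $Z'$ is again defined by equations of degree at most $d$.

Start from $Z_0=\{P=0\}$ and apply this step to $X=X_i$ and $X'=\sum_{j>i}X_j$, for $i=1,\ldots,m$. We obtain irreducible varieties $C_i$ and nonempty sets $Z_i$ with $C_i+Z_i\subseteq Z_{i-1}$ and $\Pr(X_i\in C_i)\ge(\delta/(4^md))^{m+1}$. Working backwards, choose irreducible components $Z_i^*$ with $C_i+Z_i^*\subseteq Z_{i-1}^*$. As $\dim Z_0^*<m$, we have $\dim Z_i^*=\dim Z_{i-1}^*$ for some $i$. Then $Z_{i-1}^*=z+Z_i^*$ for all $z\in C_i$. So $Z_{i-1}^*$, and therefore $Z_0$, contains a coset of the group generated by $C_i-C_i$. If $C_i$ lay in no affine hyperplane, then $P$ would vanish on $\F_p^m$ in suitable affine coordinates. This is impossible because $d<p$.
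\end{proof}

\subsection{Main results}

From now on $G=G(n,1/2)$ and $n$ is large. A quantity is \emph{polylogarithmic} if it is at most $(\log n)^{O(1)}$, and \emph{quasi-polynomial} if its logarithm is polylogarithmic. It is \emph{negligible} if, for every fixed $C$, it is eventually at most $\exp(-(\log n)^C)$. Estimates of this kind are uniform in all auxiliary data, once the exponents in the polylogarithmic hypotheses are fixed.

\begin{theorem}\label{Main}
Except with negligible probability, the following hold.

\noindent{\rm(i)} $\det W(G)\ne0$.

\noindent{\rm(ii)} Every rational orthogonal matrix $U$ for which $U^{\T}Q(G)U$ and $U^{\T}e$ are integral is a signed permutation matrix.
\end{theorem}

\begin{corollary}\label{cor}
Except with negligible probability, $G$ is determined up to isomorphism by the integers $e^{\T}Q(G)^ke$, $0\le k<2n$. In particular, Theorem~\ref{DGQS} holds.
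\end{corollary}

\begin{proof}
The matrix $U$ of Lemma~\ref{ortho} is a signed permutation matrix that fixes $e$, so it is a permutation matrix.
\end{proof}

\section{Proof of Theorem~\ref{Main}}

\subsection{Main ideas}

Put
\[
T=\exp(n^{1/50}),\qquad s=\lfloor n^{1/100}\rfloor .
\]
For a maximal ideal $\m$ of $\Z[x]$, let $\lambda$ denote the image of $x$ in the residue field. Call $\m$ \emph{large} if this field has odd characteristic and more than $T$ elements.

We must show that the group $\Gamma$ of Lemma~\ref{obs} is trivial. A composition factor $\Z[x]/\m$ of $\Gamma$ gives a nonzero vector $v$ with
\[
Qv=\lambda v,\qquad e^{\T}v=0,\qquad v^{\T}v=0 .
\]
These are three conditions, whereas $\Z[x]$ has dimension two. The sieve in Section 3.3 uses this excess to rule out all large $\m$. Section 3.4 treats characteristic $2$. It follows that all composition factors have order at most $T$, and a first moment calculation in Section 3.5 then gives $|\Gamma|\le T$. For such a small group, Section 3.2 shows that the $a_i$ are equidistributed. This is incompatible with a character given by a non-integral column of $U$, since a column has length one.

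\subsection{Typical graphs}

A \emph{near-solution} consists of an abelian group $\Gamma$, not necessarily finite, an endomorphism $\Lambda$, an element $\zeta\in\Gamma$, a set $J$ of at most $n^{1/5}$ vertices, and a vector $a\in\Gamma^n$ such that
\begin{equation}\label{near}
(Qa)_i=\Lambda a_i+\zeta\qquad(i\notin J).
\end{equation}
We say that $a$ is \emph{spread over} a finite subgroup $H$ if $a_i+a_j\in H$ for all $i,j$, including $i=j$, and
\[
\Big|\sum_i\psi(\chi(a_i-a_1))\Big|\le n/10\qquad\text{for every nontrivial character $\chi$ of $H$.}
\]
In that case, for every nontrivial $\chi$ and every $\alpha\in\R/\Z$,
\begin{equation}\label{spread}
\#\{i:\|\chi(a_i-a_1)-\alpha\|\le0.01\}\le
\begin{cases}0.56n&\text{in all cases},\\ 0.41n&\text{if }2\chi\ne0.\end{cases}
\end{equation}
Indeed, for $z_i=\psi(\chi(a_i-a_1)-\alpha)$ we have $\operatorname{Re}\sum z_i\le0.1n$, and $\sum|1+z_i+z_i^2|^2\le3.6n$ if $2\chi\neq0$. By~\eqref{spread}, the differences $a_i-a_j$ with $i,j\notin J$ generate $H$. So~\eqref{row} and~\eqref{near} show that $\Lambda H\subseteq H$ for a spread near-solution.

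The greedy selection in the next proof is adapted from Campos, Jenssen, Michelen and Sahasrabudhe~\cite{CJMS}.

\begin{lemma}\label{dich}
Let $\rho$ be $2/T$ or $\exp(-n^{1/25})$. With probability $1-\exp(-\Omega(n))$, every near-solution satisfies one of the following.

\noindent{\rm(i)} There is a set $K$ of at most $n^{1/5}$ vertices such that, for every $g\in\Gamma$, the sum $\sum_{j\in K}\eta_j(g+a_j)$ with independent fair bits $\eta_j$ takes each value with probability at most $\rho$.

\noindent{\rm(ii)} The vector $a$ is spread over a subgroup of order at most $2/\rho$.
\end{lemma}

Note that (i) cannot hold if $|\Gamma|<1/\rho$.

\begin{proof}
Put $\varepsilon=10^{-8}$. Let $K$ be a union of disjoint pairs $\{j,j'\}$. Let $\mu$ be the law of $\sum\eta_{jj'}(a_j-a_{j'})$, where the $\eta_{jj'}$ are independent and equal $0,1,-1$ with probabilities $\frac78,\frac1{16},\frac1{16}$. Its Fourier transform is
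\[
\hat\mu(\chi)=\prod\big(1-\tfrac14\sin^2\pi\chi(a_j-a_{j'})\big)\ge0 .
\]
Since $|\cos\alpha\cos\beta|\le1-\frac14\sin^2(\alpha-\beta)$, Fourier inversion bounds the probabilities in (i) by $\mu(0)$. Let $B=\{b:\mu(b)\ge(1-\varepsilon)\mu(0)\}$. This set is symmetric and contains $0$. Fourier inversion and the Cauchy--Schwarz inequality give
\begin{equation}\label{lip}
|\mu(g+b)-\mu(g)|\le\sqrt{2\varepsilon}\,\mu(0)\qquad(g\in\Gamma,\ b\in B).
\end{equation}

Start with $K=\emptyset$. While $\mu(0)>\rho$ and there are $j,j'\notin K$ with $a_j-a_{j'}\notin B$, add this pair to $K$. Each addition multiplies $\mu(0)$ by at most $1-\varepsilon/8$, so we stop with $|K|=O(n^{1/25})$. If $\mu(0)\le\rho$, then (i) holds. Otherwise fix $o\notin K$. Then $a_i\in a_o+B$ for all $i\notin K$, and we shall show that $a$ is spread over $H:=B+B$.

First we reduce to few groups. Consider the $r=2|K|+3$ elements $\zeta$, $a_j$, $\Lambda a_j$, where $j\in K\cup\{o\}$. The \emph{type} of the near-solution consists of $J$, $K$ with its pairing, $o$, and the set of integer relations among these elements with coefficients at most $n^2$ in absolute value. The lattice generated by these relations is generated by $O(r\log n)$ of them, since a maximal independent subset spans a sublattice of index at most $(rn^2)^r$. So there are $\exp(o(n))$ types. Every $a_i$ and $\Lambda a_i$ is a $\{0,\pm1\}$-combination of the $r$ elements. Hence both~\eqref{near} and the desired conclusion are unaffected if we replace $\Gamma$, $\Lambda$ and these elements by one fixed representative of the type.

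Fix a representative. For a fixed extension $a$, condition on the edges that do not join $K$ to its complement. The equations~\eqref{near} with $i\notin J\cup K$ are then independent, and each holds with probability at most $\mu(0)$. So $a$ is a near-solution with probability at most $\exp(o(n))\mu(0)^{n-|K|}$. We now apply the union bound three times. Each application discards an event of probability $\exp(-\Omega(n))$.

\emph{Step 1: $H$ is a group.} There are at most $|B|^{n-|K|}$ extensions, so we may assume $|B|\mu(0)\ge0.99$. By~\eqref{lip}, we have $\mu\ge(1-2\sqrt\varepsilon)\mu(0)$ on $H$. Therefore
\begin{equation}\label{Hsize}
|H|\mu(0)\le(1-2\sqrt\varepsilon)^{-1}.
\end{equation}
In particular, $|H|\le2/\rho$ and $|B+B|<\frac32|B|$. The latter gives $|B\cap(B+g)|>|B|/2$ for all $g\in H=B-B$. So any two of these translates meet, and $H$ is closed under subtraction.

\emph{Step 2: $a_o+a_k\in H$ for all $k$.} Suppose that this fails for some $k$. For $i\notin K$, put $g=a_i+a_k\notin H$. The set $g+B$ is disjoint from $B$, and $\mu(B)\ge0.98$. So~\eqref{lip} gives $\mu(g)\le0.1\mu(0)$. Remove from $K$ the pair containing $k$, if there is one. The resulting set $K'$ has a law $\mu'\le\frac87\mu$. Use the edges from $i$ to $K'\cup\{k\}$ and the inequality $|\cos\alpha|\le\frac34+\frac14\cos2\alpha$. For $i\notin J\cup K\cup\{k\}$, the $i$-th equation then holds with probability at most
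\[
\tfrac34\mu'(0)+\tfrac14\mu'(g)\le0.9\mu(0).
\]
As $|B|\mu(0)\le(1-\varepsilon)^{-1}$, we may discard all such extensions. Since $k=o$ is allowed, it follows that $a_i+a_j\in H$ for all $i,j$.

\emph{Step 3: character sums.} Let $\chi$ be a nontrivial character of $H$. By Hoeffding's inequality, at most a fraction $4\exp(-n/1600)$ of the vectors in $(a_o+H)^{n-|K|}$ satisfy $|\sum_{i\notin K}\psi(\chi(a_i-a_o))|>n/20$. By~\eqref{Hsize} and the choice of $\varepsilon$, we may discard these vectors for all $\chi$. Every remaining extension is spread over $H$.
\end{proof}

\begin{lemma}\label{corank}
Except with negligible probability, the following holds for every field $F$ and every $\lambda\in F$. Each principal submatrix of $Q-\lambda I$ that omits at most $2n^{3/10}$ indices has corank at most $n^{1/6}$.
\end{lemma}

\begin{proof}
Suppose that such a submatrix has corank $\kappa>n^{1/6}$. Since it is symmetric, its index set splits as $L_1\cup L_2$, where $|L_2|=\kappa$ and the block on $L_1$ is nonsingular. The Schur complement on $L_2$ vanishes. For distinct $i,j\in L_2$, this means that $\xi_{ij}=0$ exactly when $\lambda$ is a zero of
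\[
f_{ij}(x)=Q_{i,L_1}\operatorname{adj}\big((Q-xI)_{L_1,L_1}\big)\,Q_{L_1,j}.
\]
These polynomials do not depend on the edges inside $L_2$. If $f$ is the product of the nonzero ones, they have at most $|\mathcal P(f)|=n^{O(1)}$ vanishing patterns over all $F$ and $\lambda$. So the probability in question is at most
\[
\sum_{\kappa>n^{1/6}}n^{2n^{3/10}+\kappa+O(1)}\,2^{-\binom\kappa2},
\]
which is negligible.
\end{proof}

\begin{lemma}\label{span}
Except with negligible probability, the following holds. Let $\m$ be large, and let $F$ be any extension of its residue field. Let $v\in F^n$ be a nonzero near-solution with $\Lambda=\lambda$. Then, for any $\gamma_1,\ldots,\gamma_s\in F$, at most $2n^{3/10}$ entries of $v$ are $\{0,\pm1\}$-combinations of $\gamma_1,\ldots,\gamma_s$.
\end{lemma}

\begin{proof}
We may assume the conclusions of the last two lemmas. Apply Lemma~\ref{dich} with $\rho=2/T$. If $v$ were spread over $H$, then $H$ would contain every $2v_i$ and be stable under $\lambda$. It would be a nonzero vector space over $\Z[x]/\m$, contrary to $|H|\le T$. So there is a set $K$ as in Lemma~\ref{dich}(i).

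Suppose that the conclusion fails. Then there is a set $L$ of $k=\lceil n^{3/10}\rceil$ vertices, disjoint from $J\cup K$, with $v_L=Z\gamma$ for a $k\times s$ matrix $Z$ over $\{0,\pm1\}$. Fix $J,K,L,Z$, in one of $n^{O(k)}3^{sk}$ ways. Condition on all edges except those between $L$ and $K$.

Regard the equations $(Qv)_i=xv_i+\zeta$, for $i\notin J\cup K$, as a homogeneous linear system over $\Z[x]$ in the unknowns $\gamma$, $(v_j)_{j\notin L}$ and $\zeta$. The rows with $i\in L$ are random and independent, and the other rows are fixed. By Lemma~\ref{corank}, the rank of the fixed rows modulo $\m$ is within $3n^{1/5}$ of the number of unknowns. So, modulo $\m$, there is a nonsingular square submatrix of maximal size that uses at most $3n^{1/5}$ random rows. It omits $O(k)$ rows and columns, so there are $n^{O(k)}$ choices for its position.

The minors obtained by bordering this submatrix with one row and one column all lie in $\m$. Let $\mathfrak q\subseteq\m$ be a prime ideal that is minimal among those containing them. If $\mathfrak q\neq0$, it contains an irreducible factor $\varphi$ of a nonzero bordered minor $f$. By minimality, either $\mathfrak q=(\varphi)$ or some bordered minor $f'$ is not divisible by $\varphi$. Thus $\mathfrak q=0$, or $\mathfrak q\in\mathcal P(ff')$ for two nonzero bordered minors $f,f'$. Fix their positions, and expose the random rows that occur in them or in the submatrix. This leaves $n^{O(1)}$ candidates for $\mathfrak q$ and at least $k/2$ unexposed rows.

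For an unexposed row $i$, let $E_i$ be the event that all minors bordered with this row lie in $\mathfrak q$. For a fixed candidate, these events are conditionally independent. Any value of row $i$ for which $E_i$ holds is, modulo $\m$, a combination of the rows used in the submatrix. It therefore annihilates the solution given by $v$. By~\eqref{row} and the choice of $K$, at most a fraction $2/T$ of the values of row $i$ do so. Hence we need only consider candidates for which every $E_i$ has conditional probability at most $2/T$. The total probability is at most $n^{O(k)}3^{sk}(2/T)^{k/2}$, which is negligible.
\end{proof}

Call $G$ \emph{typical} if it satisfies the conclusions of Lemmas~\ref{dich}--\ref{span} and, for all $u\ne u'$, at least $0.245n$ vertices are adjacent to $u$ but not to $u'$. By these lemmas and Chernoff's bound, $G$ is typical except with negligible probability.

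\subsection{The case of a large maximal ideal}

Fix $1\le\kappa\le n^{1/6}$ and disjoint pairs of vertices $\{u_l,u_l'\}$, $1\le l\le\kappa$. Put $y_l=e_{u_l}-e_{u_l'}$ and $Y=[y_1,\ldots,y_\kappa]$. Among the vertices outside these pairs, let $I_+$ consist of those adjacent to $u_1'$ but not to $u_1$, and let $I_-$ consist of those adjacent to $u_1$ but not to $u_1'$. For an integral vector $c$, put
\[
Q_c=Q+y_1c^{\T}+cy_1^{\T}.
\]
If $c=e_i-e_j$ with $i\in I_+$ and $j\in I_-$, then $Q_c$ is the signless Laplacian of the graph obtained by replacing the edges $u_1'i,\,u_1j$ by $u_1i,\,u_1'j$. This switch preserves all degrees.

Until Proposition~\ref{large}, $G$ is a fixed typical graph, so $|I_\pm|\ge0.24n$. A \emph{step} is a random vector $\eta(e_i-e_j)$, where $\eta\in\{0,1\}$, $i\in I_+$ and $j\in I_-$ are uniform and independent. A \emph{random shift} is a sum of $S\le n^{1/20}$ independent steps, where $n^{1/20}/S$ is polylogarithmic. In particular, a random shift can be split into polylogarithmically many independent random shifts.

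Define $\Delta\in\Z[x]$ and matrices over $\mathbb Q(x)$ by
\[
\Delta=\det\begin{pmatrix}xI-Q&Y\\Y^{\T}&0\end{pmatrix},\qquad
\begin{pmatrix}xI-Q&Y\\Y^{\T}&0\end{pmatrix}^{-1}=\begin{pmatrix}R&V\\V^{\T}&-\Sigma\end{pmatrix},\qquad V=[v_1,\ldots,v_\kappa].
\]
The leading coefficient of $\Delta$ is $\pm2^\kappa$, the matrix $R$ is symmetric, and $\Sigma=\frac x2I+O(1)$ as $x\to\infty$. Moreover,
\begin{equation}\label{R}
(xI-Q)R=I-YV^{\T},\quad (xI-Q)V=Y\Sigma,\quad Y^{\T}R=0,\quad Y^{\T}V=I.
\end{equation}
Call $\m$ \emph{admissible} if it is large and $\Delta\notin\m$. All these matrices can be reduced modulo an admissible ideal. Put $v(c)=v_1+Rc$ and
\begin{align*}
f_0(c)&=\begin{cases}e^{\T}v(c)&\text{if }\kappa=1,\\ v_2^{\T}c-\Sigma_{21}&\text{if }\kappa\ge2,\end{cases}\\
f_1(c)&=c^{\T}Rc+2v_1^{\T}c-\Sigma_{11},\\
f_2(c)&=v(c)^{\T}v(c)=c^{\T}R^2c+2v_1^{\T}Rc+v_1^{\T}v_1 .
\end{align*}
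The linear part of $f_0$ is $g^{\T}c$, where $g=Re$ if $\kappa=1$ and $g=v_2$ otherwise.

\begin{lemma}\label{eqs}
Let $\m$ be large, and suppose that $Y^{\T}$ maps the kernel of $Q_c-\lambda I$ modulo $\m$ bijectively onto $(\Z[x]/\m)^\kappa$. Then $\m$ is admissible and, modulo $\m$, we have $f_1(c)=0$. If $\kappa=1$, the kernel is spanned by $v(c)$. If $\kappa\ge2$, then $f_0(c)=\Sigma_{22}=0$.
\end{lemma}

\begin{proof}
Suppose that $Y^{\T}v=0$ and $(\lambda I-Q_c)v=Yz$. Then $Yz$ is orthogonal to the kernel, so $z=0$, and hence $v=0$. When $Y^{\T}v=0$, we have $(Q_c-Q)v\in\spn Y$. So the same implication holds for $Q$, which means that $\Delta\notin\m$. By~\eqref{R},
\[
(xI-Q_c)v(c)=-f_1(c)y_1+\sum_{l\ge2}(\Sigma_{l1}-v_l^{\T}c)y_l,\qquad
(xI-Q_c)v_2=-(c^{\T}v_2)y_1+\sum_l\Sigma_{l2}y_l,
\]
the second identity being for $\kappa\ge2$. By the implication just proved, each of $v(c)$ and $v_2$ equals the kernel vector with the same image under $Y^{\T}$. So the right-hand sides vanish.
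\end{proof}

A random vector over a field $F$ is \emph{generic} if every nonzero polynomial over $\bar F$ of quasi-polynomial degree vanishes on it with negligible probability. Let $\m$ be admissible, with residue field $F$ of characteristic $p$, and let $t\in\{1,2\}$. Call $(\m,t)$ \emph{suitable} if $|F|\le T^2$, or if $t=1$ and $p>T$.

\begin{lemma}\label{linear}
Let $\m$ be admissible and let $X$ be a random shift. Let $c_1,\ldots,c_m$ be fixed values of random shifts that are linearly independent modulo $p$, with $m\ge0$ polylogarithmic. Modulo $\m$, the following hold.

\noindent{\rm(i)} If $v$ is a nontrivial $\bar F$-linear combination of $g,Rc_1,\ldots,Rc_m$, then $v^{\T}X$ takes each value with probability at most $2^{1-s}$.

\noindent{\rm(ii)} If $(\m,t)$ is suitable, then the vector with entries $g^{\T}X$ and $c_j^{\T}R^\tau X$ $(j\le m,\ 1\le\tau\le t)$ is generic.
\end{lemma}

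\begin{proof}
Let $J$ be the union of the supports of all $y_l$ and $c_j$, so that $|J|\le n^{1/5}$. By~\eqref{R}, every combination of $g$ and the $Rc_j$ is a near-solution with $\Lambda=\lambda$.

We claim that $g$, the $Rc_j$ and the $R^2c_j$ are linearly independent. Suppose that $\alpha g+Rc+R^2c'=0$, where $c,c'$ lie in the span of the $c_j$. If $\kappa\ge2$, applying $Y^{\T}$ gives $\alpha=0$. So in all cases $\alpha e+c+Rc'\in\ker R\subseteq\spn Y$. Thus $Rc'$ is constant outside $J$, and Lemma~\ref{span} gives $Rc'=0$. Comparing supports, we get $c'=0$, then $\alpha=0$ and $c=0$.

(i) We use dissociated sets, as in Tao and Vu~\cite{TV}. By the claim, Lemma~\ref{span} applies to $v$. Expose the pairs $(i,j)$ of the first $2s$ steps in turn. Keep the number $v^{\T}(e_i-e_j)$ if it is not a $\{0,\pm1\}$-combination of those already kept. While fewer than $s$ have been kept, a rejection has probability at most $2n^{3/10}/|I_+|\le n^{-1/2}$, even given $j$. So $s$ numbers are kept, except with probability at most $4^sn^{-s/2}\le2^{-s}$. Their subset sums are distinct. Exposing their bits $\eta$ last proves (i).

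(ii) Suppose first that $t=1$ and $p>T$. Split $X$ into $m+1$ random shifts and apply Lemma~\ref{box} together with (i). A nonzero polynomial of quasi-polynomial degree $d$ then vanishes with probability at most $4^{m+1}d\,2^{-(s-1)/(m+2)}$, which is negligible.

Now suppose that $|F|\le T^2$. We may take $t=2$. Let $a_i\in\Gamma=F^{2m+1}$ list the $i$-th entries of $g$, the $Rc_j$ and the $R^2c_j$. By~\eqref{R}, $a$ is a near-solution for an $F$-linear map $\Lambda$ with $(\Lambda-\lambda)^2=0$. Since $|\Gamma|<\exp(n^{1/25})$, it is spread over a subgroup $H$. This subgroup is stable under $\Lambda^{|F|}=\lambda$, so it is an $F$-subspace. It contains every $2a_i$, so $H=\Gamma$ by the claim.

Let $\chi$ be a nontrivial character of $\Gamma$, and let $z_\pm$ be the mean of $\psi(\chi(a_i))$ over $I_\pm$. The Fourier coefficient of one step is $(1+z_+\bar z_-)/2$. We have $2\chi\ne0$ and $|I_+\cup I_-|\ge0.48n$. So, by~\eqref{spread}, $z_+$ and $z_-$ cannot both be very close to the same point of the unit circle. Hence the modulus of the coefficient is bounded by an absolute constant less than $1$. After $S$ steps, the law of our vector is within $|\Gamma|\exp(-\Omega(S))$ of uniform in total variation. This is negligible. On a uniform vector, a nonzero polynomial of degree $d$ vanishes with probability at most $d/T$ by the Schwartz--Zippel lemma.
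\end{proof}

We add the quadratic terms by decoupling, in the manner of Costello, Tao and Vu~\cite{CTV}.

\begin{lemma}\label{quad}
Let $(\m,t)$ be suitable, and let $c_1,\ldots,c_m$ be polylogarithmically many independent random shifts. Let $w$ be the vector with entries
\[
g^{\T}c_j+b_j,\qquad c_j^{\T}R^\tau c_j+\ell_{j\tau}(c_j),\qquad c_i^{\T}R^\tau c_j\qquad(j\le m,\ i<j,\ 1\le\tau\le t),
\]
where the $b_j$ are fixed constants and the $\ell_{j\tau}$ are fixed affine functions. Then $w$ is generic modulo $\m$.
\end{lemma}

\begin{proof}
Suppose that $c_1,\ldots,c_{j-1}$ are linearly independent and that $c_j$ lies in their span. Then $(g^{\T}c_j,c_1^{\T}Rc_j,\ldots,c_{j-1}^{\T}Rc_j)$ lies in a proper subspace of $F^j$ determined by $c_1,\ldots,c_{j-1}$. So Lemma~\ref{linear}(i) shows that polylogarithmically many independent random shifts are linearly independent modulo $p$, except with negligible probability.

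Expose the $c_j$ in turn, as in the proof of the Schwartz--Zippel lemma. It suffices to fix linearly independent $c_1,\ldots,c_{j-1}$ and to show that the entries contributed by $c_j$ form a generic vector. Write them as $(\alpha(c_j),\gamma(c_j))$, where $\gamma$ lists the $t$ quadratic entries. Suppose that a polynomial $P\ne0$ of quasi-polynomial degree $d$ vanishes on them with probability $\delta$.

Split $c_j=c'+c''$ into two random shifts, and take three independent copies $c_1'',c_2'',c_3''$ of $c''$. By Jensen's inequality, $P$ vanishes at all three points $c'+c_l''$ with probability at least $\delta^3$. At a negligible cost, we may fix the $c_l''$ so that they and $c_1,\ldots,c_{j-1}$ are linearly independent. Put $\alpha=\alpha(c')$, $\gamma=\gamma(c')$ and $\beta_l=((c_l'')^{\T}R^\tau c')_{\tau\le t}$. The three equations take the form
\[
P(\alpha+\alpha_l,\ \gamma+2\beta_l+\gamma_l)=0\qquad(l=1,2,3),
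\]
with constant vectors $\alpha_l$ and $\gamma_l$.

Let $P_0(\alpha)$ be a nonzero coefficient of $P$, viewed as a polynomial in its last $t$ variables. Where $\prod_lP_0(\alpha+\alpha_l)\ne0$, the $l$-th equation is a nontrivial condition on $\beta_l$. So this part of the solution set has dimension at most $\dim\alpha+t+3(t-1)$, which is less than $\dim\alpha+3t$. By B\'ezout's theorem, its components have total degree at most $d^3$. Their projections that forget $\gamma$ therefore lie in a hypersurface of degree at most $d^3$. Hence every solution $(\alpha,\beta_1,\beta_2,\beta_3)$ is a zero of one fixed nonzero polynomial of degree at most $d^3+3d$. By Lemma~\ref{linear}(ii), applied to $X=c'$, the quantity $\delta^3$ is negligible.
\end{proof}

We can now prove the sieve. Its three parts concern a point, a curve, and the whole of $\operatorname{Spec}\Z[x]$, and each part is used to prove the next.

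\begin{proposition}\label{sieve}
Let $c=c_0+X$, where $X$ is a random shift with $S$ steps and $c_0$ is a fixed sum of at most $n^{1/20}-S$ steps. Each of the following events has negligible probability.

\noindent{\rm(i)} $f_0(c)$ vanishes modulo a given admissible ideal.

\noindent{\rm(ii)} $f_0(c)$ and $f_1(c)$ vanish modulo some admissible ideal containing $\varphi$, where $\varphi\in\Z[x]$ is a given nonzero polynomial with $h(\varphi)$ quasi-polynomial.

\noindent{\rm(iii)} $f_0(c)$, $f_1(c)$ and $f_2(c)$ vanish modulo some admissible ideal.
\end{proposition}

\begin{proof}
Part (i) is Lemma~\ref{linear}(i) with $m=0$. Put $t=1$ for (ii) and $t=2$ for (iii). In either case, call $c$ \emph{bad} if the event holds, and let $\delta$ be its probability. For each bad $c$, fix an ideal $\m(c)$ that witnesses this.

\emph{The cube.} Let $k=\lceil(\log n)^C\rceil$ for an arbitrary fixed $C\ge1$, and let $N=2^k$. Divide $S$ into $k$ nearly equal parts. For $1\le j\le k$, take two random shifts $c_{j,0},c_{j,1}$ whose length is the $j$-th part, all $2k$ shifts being independent. For $\omega\in\{0,1\}^k$, put
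\[
c_\omega=c_0+\sum_jc_{j,\omega_j}.
\]
Each $c_\omega$ has the same law as $c$, so the expected number of $\omega$ with $c_\omega$ bad is $\delta N$. We have
\[
f_\tau(c_\omega)=f_\tau(c_0+c_{1,\omega_1})+\sum_{j\ge2}\big(f_\tau(c_0+c_{j,\omega_j})-f_\tau(c_0)\big)+2\sum_{i<j}c_{i,\omega_i}^{\T}R^\tau c_{j,\omega_j},
\]
where the last sum is omitted for $\tau=0$. So there is one vector $w$ as in Lemma~\ref{quad}, with $O(k^2)$ entries, in which all the $f_\tau(c_\omega)$ are linear forms. For each $\omega$, the $t+1$ forms with $0\le\tau\le t$ satisfy the hypotheses of Lemma~\ref{aux}. Let $P$ be the resulting polynomial, which is not random, and put $\Phi=P(\Delta^2w)$. By Cramer's rule, the nonzero entries of $\Delta^2w$ lie in $\Z[x]$ and have $h=O(n\log n)$. Hence
\begin{equation}\label{Phi}
\Phi\in\m(c_\omega)\ \text{ whenever $c_\omega$ is bad},\qquad h(\Phi)\le n^2N^{1/(t+1)}\ \text{ if }\Phi\ne0 .
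\end{equation}

\emph{Proof of (ii).} By Lemma~\ref{Zx}(i), we may assume that $\varphi$ is irreducible. We may also assume $\varphi\nmid2\Delta$, as otherwise no admissible ideal contains it.

There is an ideal $\mathfrak n\ni\varphi$ such that $(\mathfrak n,1)$ is suitable. If $\varphi$ is nonconstant, take a maximal ideal containing it of sufficiently large characteristic. If $\varphi$ is a prime $p>T$, send $x$ to an element of $\F_p$ that is not a zero of $\Delta$. If $\varphi$ is a prime $p\le T$, take an extension of $\F_p$ of order in $(T,T^2]$, and send $x$ to a field generator that is not a zero of $\Delta$.

The coefficients of $P$ are coprime, so $P$ is nonzero modulo $\mathfrak n$. By Lemma~\ref{quad}, we have $\varphi\nmid\Phi$ except with negligible probability. In that case,~\eqref{Phi} and Lemma~\ref{Zx}(ii) show that the ideals $\m(c_\omega)$ take at most $2h(\varphi)n^2N^{1/2}$ distinct values.

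Suppose that $\omega_j\ne\omega_j'$, and condition on all shifts except $c_{j,\omega_j}$. This fixes $c_{\omega'}$. By (i), the probability that $c_\omega$ and $c_{\omega'}$ are both bad with $\m(c_\omega)=\m(c_{\omega'})$ is negligible. Since $N$ is quasi-polynomial, we obtain
\[
\delta\le2h(\varphi)n^2N^{-1/2}+(\text{a negligible term}).
\]
As $C$ is arbitrary, (ii) follows.

\emph{Proof of (iii).} Repeat the construction for each half-cube $\{\omega:\omega_j=b\}$, using only the entries of $w$ that do not involve $c_{j,1-b}$. This gives $\Phi_{j,b}\in\Z[x]$, which is independent of $c_{j,1-b}$ and satisfies~\eqref{Phi} on that half-cube. There is an admissible ideal whose residue field has prime order in $(T,2T]$. By Lemma~\ref{quad} for this ideal, $\Phi$ and all the $\Phi_{j,b}$ are nonzero, except with negligible probability. We work on this event.

Call a bad $\omega$ \emph{predicted} if $\Phi_{j,1-\omega_j}\in\m(c_\omega)$ for some $j$, and \emph{unpredicted} otherwise. The polynomial $\Phi_{j,1-\omega_j}$ does not depend on $c_{j,\omega_j}$. Condition on the other shifts and apply (ii) with this polynomial as $\varphi$. It follows that each $\omega$ is predicted with negligible probability.

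We count the unpredicted points deterministically. Let $\omega,\omega'$ be two of them, with $\omega_j\ne\omega_j'$. Then $\Phi_{j,\omega_j'}$ lies in $\m(c_{\omega'})$ but not in $\m(c_\omega)$. So unpredicted points have distinct ideals. Assign to each of them an irreducible factor $\varphi$ of $\Phi$ that lies in its ideal. If $\omega$ and $\omega'$ receive the same $\varphi$, then $\varphi$ divides neither $\Phi_{j,0}$ nor $\Phi_{j,1}$. But the ideal of every bad point contains one of these two polynomials. By Lemma~\ref{Zx}(ii), each $\varphi$ is therefore assigned at most $4h(\varphi)n^2N^{1/3}$ times. Summing over $\varphi$ gives at most $8n^4N^{2/3}$ unpredicted points. Hence
\[
\delta\le8n^4N^{-1/3}+(\text{a negligible term}),
\]
and (iii) follows because $C$ is arbitrary.
\end{proof}

We return to the random graph. Fix a prime $p_0\in(T,2T]$.

\begin{proposition}\label{large}
Except with negligible probability, there is no large ideal $\m$ with a nonzero vector $v$ over $\Z[x]/\m$ such that $Qv=\lambda v$, $e^{\T}v=0$, and either $v^{\T}v=0$ or $p_0\in\m$.
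\end{proposition}

\begin{proof}
Let $\delta$ be the probability that $G$ is typical and has such an ideal. For such a graph, the kernel of $Q-\lambda I$ has dimension $\kappa\le n^{1/6}$. Choose $\kappa$ disjoint pairs at random, one after another. Before each choice, some nonzero kernel vector is orthogonal to the earlier $y_l$. By Lemma~\ref{span}, it takes no value more than $2n^{3/10}$ times. So it is orthogonal to the next $y_l$ with probability $O(n^{-7/10})$. Hence $Y^{\T}$ is bijective on the kernel with probability at least $1/2$.

Let $E_Y$ be the set of graphs that have an ideal as in the statement for which $Y^{\T}$ is bijective on the kernel. By averaging, we can fix $\kappa$ and $Y$ so that $\Pr(G\text{ is typical and }G\in E_Y)\ge\delta/(2n)$.

Given $G$, draw a random shift $X$ with $S=\lfloor n^{1/20}\rfloor$ steps. Call the outcome \emph{clean} if $I_\pm\neq\emptyset$ and the $2S$ chosen vertices are distinct. For typical $G$, this has probability at least $1/2$. For a clean outcome, $Q_X=Q(G')$ for a graph $G'$ with the same values of $|I_\pm|$. Exchange $G$ with $G'$, and exchange $i$ with $j$ in each step with $\eta=1$. This is a probability-preserving involution on the clean outcomes. Therefore
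\[
\frac{\delta}{4n}\le\Pr(\text{clean},\ G\in E_Y)=\Pr(\text{clean},\ G'\in E_Y).
\]
In the last probability, we may assume at a negligible cost that $G$ is typical. Apply Lemma~\ref{eqs}. If $\kappa\ge2$, then $X$ satisfies the event in Proposition~\ref{sieve}(ii) with $\varphi=\Delta\Sigma_{22}\neq0$. If $\kappa=1$, then it satisfies the event in (iii), or the event in (ii) with $\varphi=p_0$. So $\delta$ is negligible.
\end{proof}

\subsection{The case $p=2$}

In characteristic $2$, the condition $v^{\T}v=0$ follows from $e^{\T}v=0$. We use the congruence modulo $4$ in Lemma~\ref{obs}(iii) instead.

\begin{lemma}\label{two}
Except with negligible probability, every $Q$-invariant subspace of $\F_2^n$ in which all weights are divisible by $4$ has dimension at most $n^{1/200}$.
\end{lemma}

\begin{proof}
Modulo $2$, the matrix $Q$ is uniform among the symmetric matrices that annihilate $e$. So it defines a uniform symmetric bilinear form on $\F_2^n/\langle e\rangle$. Let $C$ be a subspace in which all weights are divisible by $4$. Then $C+\langle e\rangle\subseteq C^\perp$. Let $d\le n/2$ be the dimension of the image of $C$ in $\F_2^n/\langle e\rangle$. Put $\epsilon=1$ if $e\in C$, and $\epsilon=0$ otherwise. The image of $C^\perp$ has dimension $n-1-d-\epsilon$. Invariance means that the form vanishes on $C\times C^\perp$, which has probability
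\[
2^{-d(n-1-d-\epsilon)+\binom d2}.
\]

There are at least $\frac14 2^{d^2+\epsilon d}$ sequences $z_1,\ldots,z_d\in C$ that are independent modulo $e$. Each of them, together with $\epsilon$, determines $C$. Given $z_1,\ldots,z_{j-1}$, the vector $z_j$ lies in the space $\{e,z_1,\ldots,z_{j-1}\}^\perp$ of dimension $n-j$. On this space, half the weight modulo $2$ is a quadratic form whose bilinear form has rank at least $n-2j$. So it vanishes on at most a fraction $\frac12(1+2^{-(n-2j)/2})$ of the space. The total number of sequences is therefore $O(2^{d(n-1)-\binom{d+1}2})$. Combining the three estimates, the expected number of invariant $C$ with given $d$ and $\epsilon$ is $O(2^{-d})$. Sum over $d>n^{1/200}-1$.
\end{proof}

\subsection{Obstructions of moderate order}

The next calculation follows the Fourier approach to moments of random cokernels developed by Wood~\cite{Wo}.

\begin{proposition}\label{moment}
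The probability that $G$ is typical and has an obstruction with $T<|\Gamma|\le T^2$ and $2$-rank at most $n^{1/200}$ is at most $T^{-1+o(1)}$.
\end{proposition}

\begin{proof}
Put $d=n^{1/200}$, so that $4^{d^2}=T^{o(1)}$. We write $\lesssim$ for inequality up to a factor $T^{o(1)}$. By Lemma~\ref{dich}, the vector $a$ of such an obstruction is spread over a subgroup $H$. Since the $a_i$ generate $\Gamma$, the index of $H$ is at most $2$, and all $a_i$ lie in the coset $a_*+H$ that generates $\Gamma/H$. Fix $\Gamma$, $\Lambda$, one of the at most $2^d$ possible subgroups $H$, and $a_*$. Write $a_i=a_*+b_i$.

Let $\mathcal B$ be the group of bilinear maps $\beta\colon H\times H\to\R/\Z$. Let $\mathcal S$ be the subgroup of those with $\beta(b,b')=-\beta(b',b)$. If $H=\bigoplus\Z/m_i$ and $\Pi=\prod_{i<j}\gcd(m_i,m_j)$, then $|\mathcal B|=|H|\Pi^2$ and $|\mathcal S|\le2^d\Pi$. Hence
\begin{equation}\label{skew}
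|\mathcal S|^2\lesssim|\mathcal B|/|H| .
\end{equation}

\emph{Step 1: the number of vectors.} The conditions $\sum a_i=0$ and $\sum a_i\otimes a_i=0$ determine $\sum b_i$ and the image of $\sum b_i\otimes b_i$ in $\Gamma\otimes\Gamma$. Since $2\Gamma\subseteq H$, the kernel of $H\otimes H\to\Gamma\otimes\Gamma$ is killed by $4$. So it has order at most $4^{d^2}$. For independent uniform $b_i\in H$, the pair $(\sum b_i,\sum b_i\otimes b_i)$ takes any given value with probability at most
\[
\frac1{|H||\mathcal B|}\sum_{\chi\in\hat H,\ \beta\in\mathcal B}\big|\mathbb E_b\,\psi(\chi(b)+\beta(b,b))\big|^n .
\]
If $\beta\in\mathcal S$, then $b\mapsto\beta(b,b)$ is a character, and only one $\chi$ contributes. If $\beta\notin\mathcal S$, then the squared modulus of the mean is at most the proportion of $b$ with $\beta(b,\cdot)+\beta(\cdot,b)=0$, which is at most $1/2$. These terms total $o(1)$, because $|H||\mathcal B|=\exp(o(n))$. So the number of vectors $a$ satisfying both conditions is
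\begin{equation}\label{count}
\lesssim|H|^{n-1}|\mathcal S|/|\mathcal B| .
\end{equation}

\emph{Step 2: the probability for one vector.} Fix $a$ spread over $H$. We claim that
\begin{equation}\label{prob}
\Pr\big((Qa)_i=\Lambda a_i\text{ for all }i\big)\lesssim|\mathcal S||H|^{-n}.
\end{equation}
For $u\in\hat H^n$, put $\theta_{ij}=(u_i+u_j)(a_i+a_j)$ and $\mathcal E(u)=\sum_{i<j}\|\theta_{ij}\|^2$. By~\eqref{row} and Fourier inversion on $H^n$, the probability is at most
\[
|H|^{-n}\sum_u\prod_{i<j}|\cos\pi\theta_{ij}|\le|H|^{-n}\sum_u\exp(-2\mathcal E(u)).
\]

By~\eqref{spread}, random sampling, and a union bound over $\chi$ and $100$ equally spaced values of $\alpha$, there is a set $K$ of $O(\log|H|)$ indices such that
\[
\sum_{j\in K}\|\chi(b_j)-\alpha\|^2\ge8\log|H|\qquad\text{for all $\chi\neq0$ and all $\alpha$.}
\]
Fix $(u_j)_{j\in K}$ and $i\notin K$. Then at most one value of $u_i$ gives $\sum_{j\in K}\|\theta_{ij}\|^2<2\log|H|$, since the difference of two such values would violate the last inequality. Hence
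\[
\sum_u\exp(-\mathcal E(u))\le|H|^{|K|}(1+|H|^{-1})^n=\exp(O(n^{1/25})).
\]
So the terms with $\mathcal E(u)>n^{1/10}$ contribute $o(1)$ to $\sum_u\exp(-2\mathcal E(u))$. It remains to count the $u$ with $\mathcal E(u)\le n^{1/10}$.

Let $r\in\Z^n$ satisfy $\sum r_i=0$, $\sum r_ib_i=0$ and $\sum|r_i|=O(\log|H|)$. For $j$ outside the support of $r$,
\[
\sum_ir_i\theta_{ij}=\Big(\sum_ir_iu_i\Big)(b_j)+(\text{a term independent of }j).
\]
The squared norms of these quantities add up to $O(n^{1/10}\log^2|H|)=o(n)$. So~\eqref{spread} forces $\sum r_iu_i=0$. The nontrivial Fourier coefficients of a uniformly chosen difference $b_i-b_j$ are at most $0.01$. Hence every element of $H$ is a sum of $O(\log|H|)$ such differences. It follows that $b_i-b_j\mapsto u_i-u_j$ extends to a homomorphism $H\to\hat H$. In other words, $u_i=u_*+\beta(b_i,\cdot)$ for some $u_*\in\hat H$ and $\beta\in\mathcal B$. Then
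\[
\theta_{ij}=\beta(b_i,b_j)+\beta(b_j,b_i)+\phi(b_i)+\phi(b_j)+2u_*(2a_*),
\]
where $\phi(b)=2u_*(b)+\beta(b,2a_*)+\beta(b,b)$.

For fixed $i$ and $i'$, the difference $\theta_{ij}-\theta_{i'j}$ is a constant plus a character evaluated at $b_j$. By~\eqref{spread}, this character is trivial. As the differences $b_i-b_{i'}$ generate $H$, we get $\beta\in\mathcal S$. Now $\phi$ is a character, and the same argument applied to $\theta_{1j}$ gives $\phi=0$. So $\beta$ determines $2u_*$, and there are at most $2^d|\mathcal S|$ choices of $u$. This proves~\eqref{prob}.

\emph{Step 3: summation.} By~\eqref{skew}, \eqref{count} and~\eqref{prob}, the expected number of spread obstructions with given $\Gamma$ and $\Lambda$ is $\lesssim|\Gamma|^{-2}$. The group $\Aut\Gamma$ acts freely on the spread obstructions with group $\Gamma$. So the required probability is
\[
\lesssim\sum_{T<|\Gamma|\le T^2}\frac{|\End\Gamma|}{|\Aut\Gamma|}\,|\Gamma|^{-2},
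\]
where the sum is over isomorphism classes. Suppose that $k$ distinct prime powers occur as orders of the primary cyclic factors of $\Gamma$. Modulo its radical, $\End\Gamma$ is a product of $k$ matrix rings over prime fields. So $|\End\Gamma|/|\Aut\Gamma|\le4^k$, which is $T^{o(1)}$ because $k!\le|\Gamma|$. There are $m^{o(1)}$ abelian groups of order $m$. The sum is therefore at most $T^{-1+o(1)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main}]
Except with negligible probability, $G$ is typical, satisfies the conclusions of Proposition~\ref{large} and Lemma~\ref{two}, and has no obstruction as in Proposition~\ref{moment}. Assume all of this.

(i) Suppose that $\det W=0$. Then the null space of $W^{\T}$ over $\F_{p_0}$ is nonzero, $Q$-invariant and orthogonal to $e$. For an eigenvalue $\lambda$ of $Q$ on this space, it yields an eigenvector over $\F_{p_0}(\lambda)$ that is orthogonal to $e$. This contradicts Proposition~\ref{large}.

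(ii) Let $(\Gamma,\Lambda,a)$ be the obstruction attached to $U$ in Lemma~\ref{obs}. Its $2$-rank is at most $n^{1/200}$ by Lemmas~\ref{obs}(iii) and~\ref{two}. Let $F=\Z[x]/\m$ be a composition factor of $\Gamma$. By Nakayama's lemma, $F$ is also a quotient of $\Gamma$. If $F$ has characteristic $2$, the bound on the $2$-rank gives $|F|\le T$. Otherwise, the image $v\in F^n$ of $a$ is nonzero and satisfies $Qv=\lambda v$ and $e^{\T}v=v^{\T}v=0$. So $|F|\le T$ by Proposition~\ref{large}.

If $|\Gamma|>T$, then a composition series gives a quotient of order in $(T,T^2]$. This is an obstruction of the kind that we have excluded. Hence $|\Gamma|\le T$, and by Lemma~\ref{dich} the vector $a$ is spread over some subgroup $H$.

Let $q$ be a column of $U$, and let $\chi$ be the character of $\Gamma$ with $\chi(a_i)=q_i\bmod1$. Since $\sum q_i^2=1$, we have
\[
\Big|\sum_i\psi(q_i)\Big|\ge n-2\pi^2>n/10 .
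\]
So $\chi$ is trivial on $H$, that is, $q_i+q_j\in\Z$ for all $i,j$. Thus the entries of $q$ are all integers or all halves of odd integers. The second case would give $\sum q_i^2\ge n/4>1$. Hence $U$ is an integral orthogonal matrix, that is, a signed permutation matrix.
\end{proof}

\section{An example}

Godsil--McKay switching~\cite{GM}, in its form for the signless Laplacian~\cite{HS}, shows what an exceptional graph looks like. Suppose that the vertices $1,2,3,4$ are pairwise non-adjacent and have equal degrees. Suppose also that every other vertex has an even number of neighbours among them. Let
\[
U=\frac12\begin{pmatrix}-1&1&1&1\\1&-1&1&1\\1&1&-1&1\\1&1&1&-1\end{pmatrix}\oplus I_{n-4}.
\]
Then $Ue=e$ and $U^{\T}Q(G)U=Q(G')$. In $G'$, each vertex that had two neighbours in $\{1,2,3,4\}$ is joined to the other two instead. The obstruction of Lemma~\ref{obs} is $\Gamma=\Z/2$ with $a=(1,1,1,1,0,\ldots,0)^{\T}$. This vector is not spread, so $G$ is not typical.

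The conditions on adjacency and parity hold with probability $2^{-6}\cdot2^{-(n-4)}$. Given them, the four degrees are equal exactly when a lazy simple random walk on $\Z^3$ is at the origin after $n-4$ steps. This has probability $\Theta(n^{-3/2})$. So the exceptional probability in Theorem~\ref{Main} is at least of order $n^{-3/2}2^{-n}$.

\section{Conclusions}

We have shown that the signless Laplacian spectra of a graph and its complement determine almost every graph. In contrast with Theorem~\ref{QJW}, no information on square factors of $\det W$ is needed. In contrast with Theorem~\ref{Xiang}, the vector $e$ is never randomized.

The problem for a single spectrum is not settled here, either for $A$ or for $Q$. The second spectrum enters our proof in two ways. It makes the orthogonal matrix rational, and it supplies the condition $e^{\T}v=0$. Without this condition there are only two equations on $\operatorname{Spec}\Z[x]$, and the count in Proposition~\ref{sieve}(iii) gives no saving. It would also be interesting to find the true proportion of graphs that are not DGQS. We expect it to be $2^{-n}$ up to a polynomial factor, with the main contribution coming from the example in Section 4.

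\end{document}
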